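\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hev}{H^{\mathrm{ev}}}
\newcommand{\mm}{\mathfrak{m}}

\title[Nonsolvable plane Cremona groups in higher rank]{The conjugacy classes of finite nonsolvable plane Cremona groups in Cremona groups of higher rank.}
\author{Claude}
\date{Autonomous unpublished manuscript}

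\begin{document}

\begin{abstract}
We determine, for every $N$, when two finite nonsolvable subgroups of $\Cr_2(\CC)$ become conjugate in $\Cr_N(\CC)$. For $N=3$ no two conjugacy classes merge. For $N\ge 4$ exactly two do, namely the icosahedral groups of the plane and of the quintic del Pezzo surface. We separate this pair in rank three by a new birational invariant of threefolds with a group action, built from fixed points and orbifold quantum cohomology. The same invariant completes the classification of the finite nonabelian simple subgroups of $PGL(4,\CC)$ up to conjugacy in $\Cr_3(\CC)$.
\end{abstract}

\maketitle

\section{Introduction.}

Finite subgroups of the Cremona group $\Cr_2(\CC)$ were first studied by Bertini, Kantor and Wiman. Manin and Iskovskikh translated the subject into the birational geometry of rational surfaces with a group action, and Dolgachev and Iskovskikh \cite{DI} carried out the classification on this basis. Tsygankov \cite{Tsy} gave equations for the minimal surfaces in the case of nonsolvable groups. These surfaces form families of arbitrarily large dimension.

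The group $\Cr_2(\CC)$ embeds in $\Cr_N(\CC)$ by acting trivially on the additional variables. The equivariant form of Zariski's cancellation problem asks how much of the classification survives this embedding.

\begin{definition}
Let $G$ be a finite group. We write $X\sim X'$ if there is a $G$-equivariant birational map between the $G$-varieties $X$ and $X'$. They are \emph{stably birational} if $X\times\PP^k\sim X'\times \PP^k$ for some $k$, where $G$ acts trivially on $\PP^k$.
\end{definition}

Thus subgroups regularized on surfaces $S$ and $S'$ are conjugate in $\Cr_N(\CC)$ if and only if $S\times\PP^{N-2}\sim S'\times\PP^{N-2}$ for some identification of the two groups.

Cancellation can fail, as was found by Lemire, Popov and Reichstein \cite{LPR}. Further examples are given in \cite{HT} and \cite{TZ}. Bogomolov and Prokhorov \cite{BP}, \cite{Pr} obtained obstructions to stable conjugacy from the cohomology of the Picard group.

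The delicate case is that of two actions which are stably birational, since then all stable obstructions vanish. This happens for the smallest nonsolvable group. The group $A_5$ has three conjugacy classes in $\Cr_2(\CC)$ (see \cite{BT}, \cite{DI}, \cite{Ch}). Two of them, given by the plane and by the quintic del Pezzo surface $X_5$, are stably birational \cite{HT}. The corresponding threefolds are not birationally rigid; some of their models are described in \cite{CS} and \cite[Section 4]{Kr}. To our knowledge it was not known whether they are equivariantly birational. We show that they are not, and we obtain the following complete answer.

\begin{theorem}\label{main}
Let $G$ and $G'$ be finite nonsolvable subgroups of $\Cr_2(\CC)$ which are not conjugate in $\Cr_2(\CC)$.
\begin{enumerate}
\item They are not conjugate in $\Cr_3(\CC)$.
\item Let $N\ge 4$. They are conjugate in $\Cr_N(\CC)$ if and only if they belong to the two classes given by the actions of $A_5$ on $\PP^2$ and on $X_5$.
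\end{enumerate}
\end{theorem}

In $\Cr_3(\CC)$ both exceptional classes become groups of projective transformations. So the proof also solves the conjugacy problem for simple collineation groups of space.

\begin{theorem}\label{linear}
Two finite nonabelian simple subgroups of $PGL(4,\CC)$ are conjugate in $\Cr_3(\CC)$ if and only if either they are conjugate in $PGL(4,\CC)$, or both are isomorphic to $A_5$ and neither lifts to $GL(4,\CC)$.
\end{theorem}

The main new ingredient applies to every finite group $G$ with the following property:
\begin{equation}\label{star}
\parbox{0.8\textwidth}{no nontrivial normal subgroup of $G$ has a faithful two-dimensional representation whose character is invariant under conjugation by $G$.}
\end{equation}
All nonabelian simple groups have this property.

\begin{theorem}\label{invariant}
Let $G$ satisfy \eqref{star}, and let $g,h\in G$ generate a noncyclic abelian group. There is an equivariant birational invariant $I(Y)\in\CC$ of smooth projective threefolds $Y$ with a faithful $G$-action such that
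\begin{equation}\label{formula}
I(Y)=\Tr\bigl(h\mid \Hev(Y^g)\bigr)+2\,|Y^G|
\end{equation}
whenever $G$ acts trivially on $H^2(Y,\CC)$.
\end{theorem}

Formula \eqref{formula} is topological, but on the intermediate models of a birational map its first term must be replaced by a number defined through quantum cohomology. The use of the blocks (``atoms'') of quantum cohomology in birational geometry is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, and rests on Iritani's blowup theorem \cite{Ir2}. Cavenaghi, Katzarkov and Kontsevich \cite{CKK} combined atoms with fixed curves of large genus for cyclic groups. They also proposed the use of twisted sectors, assuming a conjectural blowup formula for orbifolds. For surfaces, categorical atoms and their Brauer classes appear in \cite{ESS}.

We need twisted sectors, because the $G$-set of ordinary blocks changes in the same way when one blows up a fixed point or an invariant rational curve. We do not assume the conjecture of \cite{CKK}. The numerical identity that we need is proved directly, using the variety with $\CC^*$-action employed in \cite{Ir2} and the invertibility of the Seidel element \cite{Se}, \cite{Ir1}.

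The invariant also applies to some solvable groups, and Theorem \ref{solvable} treats an infinite series of them. We do not solve the cancellation problem for solvable groups in general. In particular, we do not decide whether the binary dihedral conic bundles of \cite[Section 8]{Pr} are stably linearizable.

Sections \ref{DelPezzo} and \ref{ConBundle} treat stable conjugacy for del Pezzo surfaces and for conic bundles by classical methods. Section \ref{Quantum} contains the proof of Theorem \ref{invariant} and does not depend on them. Theorems \ref{main} and \ref{linear} are proved in Section \ref{Conjugate}. Section \ref{List} lists the resulting classes.

We work over $\CC$ and use the following notation.
\begin{itemize}
\item $\bar A_5$ is the binary icosahedral group, and $U$, $U'$ are its two-dimensional irreducible representations.
\item $V_3$ is either of the three-dimensional irreducible representations of $A_5$, and $V_4$ is the four-dimensional one.
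\item $L_2(7)$ is the simple group of order $168$.
\item $\PP(V)$ is the space of lines in $V$. A factor $\PP^k$ added to a $G$-variety carries the trivial action.
\item $Y^g$ and $Y^G$ are fixed loci, and $\Hev$ is the cohomology of even degree with complex coefficients.
\end{itemize}

\section{Case of del Pezzo surfaces.}\label{DelPezzo}

In this section and the next one, a $G$-surface is a smooth projective rational surface with a faithful action of $G$. It has \emph{conic type} if it is equivariantly birational to a $G$-equivariant conic bundle. We first collect the known facts that we use.

\begin{lemma}\label{known}
\begin{enumerate}
\item \textup{(No-name lemma.)} If $G$ acts faithfully on an irreducible variety $X$ and $\mathcal E$ is a $G$-vector bundle of rank $r$ on $X$, then $\mathcal E$ has a basis of invariant rational sections. In particular $\mathcal E\sim X\times\PP^r$ and $\PP(\mathcal E)\sim X\times \PP^{r-1}$.
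\item \textup{(\cite[Appendix]{RY}.)} The existence of a fixed point of a given abelian subgroup is a stable birational invariant of smooth projective $G$-varieties.
\item \textup{(\cite{BP}.)} For every subgroup $G_1\subset G$ the group $H^1(G_1,\Pic S)$ is a stable birational invariant of a $G$-surface $S$. If $|G_1|=2$, it is $\ZZ_2^{2p}$ when $G_1$ fixes a curve of genus $p>0$, and it is zero when there is no such curve.
\item \textup{(\cite[Theorem 1.2]{Pr}.)} For a $G$-minimal del Pezzo surface, all the groups in \textup{(3)} vanish if $K_S^2\ge5$, and some of them does not vanish if $K_S^2\le 3$.
\end{enumerate}
\end{lemma}

The next statement is taken from the classification.

\begin{theorem}[{\cite{DI}}]\label{dplist}
Let $G$ be nonsolvable. A $G$-surface which is not of conic type is equivariantly birational to one of the following. Each action is unique up to isomorphism and an automorphism of $G$.
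\begin{center}
\begin{tabular}{l|l}
surface & group\\ \hline
$\PP^2$ & $A_5$, $L_2(7)$, $A_6$\\
the quadric, with the rulings interchanged & $\ZZ_2\times A_5$, $S_5$, $A_5\wr S_2$\\
$X_5$ & $A_5$, $S_5$\\
the Clebsch cubic & $S_5$\\
the double plane branched along Klein's quartic & $L_2(7)$, $\ZZ_2\times L_2(7)$
\end{tabular}
\end{center}
\end{theorem}

\begin{proof}
A minimal model is a del Pezzo surface with $\Pic(S)^G\simeq\ZZ$. These are listed in \cite[Sections 4 and 6]{DI}; see also \cite[Section 2]{Tsy}. An action on $\PP^2$ with a fixed point has conic type.

We give the argument for the quadric, since the action of $S_5$ on it is omitted in \cite{Tsy}. Let $G_0$ be the subgroup of index two which preserves the rulings. Both its projections to $PGL(2,\CC)$ have image $A_5$, so $G_0$ is $A_5\times A_5$ or $A_5$. In the first case $G$ is the whole normalizer $A_5\wr S_2$ of $G_0$. In the second case $G$ is $\ZZ_2\times A_5$ or $S_5$, and the surface is coinduced from the action of $G_0$ on one factor. The two actions of $A_5$ on $\PP^1$ differ by an automorphism which extends to $G$.
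\end{proof}

Now we compare these surfaces with each other and with those of conic type.

\begin{theorem}\label{dpstable}
Let $G$ be nonsolvable, let $S$ be a surface from Theorem \ref{dplist}, and let $S'$ be a $G$-surface stably birational to $S$. Then either $S$ and $S'$ define conjugate subgroups of $\Cr_2(\CC)$, or they define the classes of $A_5$ on $\PP^2$ and on $X_5$.
\end{theorem}

\begin{proof}
By Lemma \ref{base} below, a surface of conic type has a conic bundle model on whose base $G$ acts through $A_5$. Only the groups $A_5$ and $\ZZ_2\times A_5$ in the table have such a quotient. So there are four groups to consider. Let $\langle g,h\rangle\simeq\ZZ_2^2$ be a subgroup of $A_5$. It has no fixed point on $\PP^1$.

Let $G=A_5$. The subgroup $\langle g,h\rangle$ has a fixed point on $\PP^2$. It also has one on $X_5$, since as an $S_4$-surface $X_5$ is the blowup of $\PP^2$ at four points. It has none on a surface of conic type.

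Let $G=\langle\tau\rangle\times A_5$, where $A_5$ acts diagonally on $\PP^1\times\PP^1$ and $\tau$ interchanges the factors. If $g$ fixes $x\in\PP^1$, then $\langle g,h\tau\rangle$ fixes $(x,hx)$. This subgroup has no fixed point on a surface of conic type.

Let $G=S_5$. The subgroup $\langle g,h\rangle$ has a fixed point on $X_5$ and none on the quadric. Lemma \ref{known}(4) separates the cubic from both surfaces.

Finally, Lemma \ref{known}(4) separates the two surfaces with $G=L_2(7)$.
\end{proof}

The remaining pair is described by two known constructions (cf.\ \cite{HT}).

\begin{lemma}\label{rank3}
For $G=A_5$ we have $\PP(V_3)\times\PP^1\sim\PP(V_3\oplus\CC)$ and $X_5\times\PP^1\sim\PP(V_4)$.
\end{lemma}

\begin{proof}
The first assertion is the no-name lemma for the tautological line bundle. An open subset of $\PP(V_4)$ parametrizes five ordered points of the affine line up to affine maps, so it is $M_{0,6}$. Forgetting the sixth point maps it equivariantly to $\overline M_{0,5}=X_5$. The generic fibre descends to a conic over $\CC(X_5)^{G}$ which has a point of degree five. Such a conic is a projective line.
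\end{proof}

\begin{lemma}\label{rank4}
Let $V$ be a three-dimensional representation of a finite group $G$ which acts faithfully on $\PP(V)$. Let $S$ be a del Pezzo $G$-surface. Suppose that either $K_S^2=5$, or $K_S^2=6$ and there is an equivariant rational map $\PP(V)\dashrightarrow S$. Then $S\times\PP^2\sim\PP(V)\times\PP^2$.
\end{lemma}

\begin{proof}
The no-name lemma gives $S\times\PP^2\sim S\times\PP(V)$. The generic fibre of the projection to $\PP(V)$ descends to a del Pezzo surface over $\CC(\PP(V))^G$. It has a rational point, by \cite{SD} in degree five and by assumption in degree six. Hence it is rational over this field \cite{Ma}.
\end{proof}

\section{Case of conic bundles.}\label{ConBundle}

In this section $G$ is nonsolvable. We put $L=\CC(t)$. By Tsen's theorem the generic fibre of a conic bundle over $\PP^1$ is $\PP^1_L$.

\begin{lemma}\label{base}
Let $S$ be a $G$-surface of conic type. Then one of the following holds.
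\begin{enumerate}
\item $G=A_5\times A_5$, and $S\sim\PP^1\times\PP^1$ with the product action.
\item The solvable radical $K$ of $G$ has quotient $A_5$, and $S$ is equivariantly birational to a conic bundle for which $K$ is the kernel of the action on the base.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a conic bundle model. If the kernel of the action on the base is solvable, we are in case (2). Otherwise the kernel is a subgroup $A_5\subset PGL(2,L)$. Its embedding is conjugate over $\bar L$ to a constant one. The conjugating element is unique, because $A_5$ has trivial centralizer, so it is defined over $L$. In the resulting coordinate each element of $G$ has the form $(x,t)\mapsto(a(t)x,b(t))$, where $a(t)$ normalizes $A_5$. Hence $a(t)\in A_5$, and $G=A_5\times G_B$ with the product action. If $G_B$ is solvable, the other projection gives case (2).
\end{proof}

Case (1) gives a single conjugacy class, and its group does not occur in case (2). Assume from now on that we are in case (2).

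The group $K$ is cyclic, dihedral, $A_4$ or $S_4$, so $\Aut(K)$ is solvable. Therefore the last term $D$ of the derived series of $G$ centralizes $K$. We have $G=KD$, the group $D$ is $A_5$ or $\bar A_5$, and $|K\cap D|\le 2$.

Choose a set $\Sigma\subset K$ of involutions as in the following table. The table also gives the centralizer $Z$ of $K$ in $PGL(2,\bar L)$.
\begin{center}
\begin{tabular}{l|l|l}
$K$ & $\Sigma$ & $Z$\\ \hline
$1$ & empty & $PGL(2)$\\
$\ZZ_2$ & the generator & $\mathbb G_m\rtimes\ZZ_2$\\
$\ZZ_m$, $m\ge3$ & empty & $\mathbb G_m$\\
$\ZZ_2^2$ & two generators & $\ZZ_2^2$\\
dihedral of order $\ge 6$ & one noncentral involution & $\ZZ_2$\\
$A_4$, $S_4$ & empty & $1$
\end{tabular}
\end{center}
For $\iota\in\Sigma$ let $\mathrm{Fix}(\iota)$ be the pair of its fixed points in $\PP^1(\bar L)$. Writing the cyclic and dihedral groups in terms of $x\mapsto\varepsilon x$ and $x\mapsto 1/x$, one sees that in every line of the table
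\begin{equation}\label{simply}
Z/Z^0\ \text{ acts simply transitively on }\ \prod_{\iota\in\Sigma}\mathrm{Fix}(\iota).
\end{equation}

Let $C_\iota$ be the horizontal part of the fixed locus of $\iota$. It is a smooth double cover of the base, and $D$ acts on it. If it is reducible, then the perfect group $D$ preserves each of its two components. If it is irreducible, then its branch locus contains an orbit of $A_5$. Such an orbit has at least $12$ points, so $C_\iota$ has genus at least $5$.

\begin{theorem}\label{cbstable}
Let $S$ and $S'$ be conic bundles as in Lemma \ref{base}\textup{(2)}, with the same group $G$. Consider the condition:
\begin{quote}
for each $\iota\in\Sigma$, the curves $C_\iota$ and $C'_\iota$ are either both reducible or $D$-equivariantly isomorphic.
\end{quote}
\begin{enumerate}
\item If $S$ and $S'$ are stably birational, then the condition holds.
\item If the condition holds, then $S$ and $S'$ define conjugate subgroups of $\Cr_2(\CC)$.
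\end{enumerate}
\end{theorem}

\begin{proof}
(1) Suppose that $C_\iota$ is irreducible. By Lemma \ref{known}(3) so is $C_\iota'$, and the genera are equal. An equivariant birational map $S\times\PP^k\dashrightarrow S'\times\PP^k$ is defined at the generic point of the divisor $C_\iota\times\PP^k$. It gives a $D$-equivariant rational map from this divisor to $(S')^\iota$. The image is irreducible and $D$-invariant. It does not lie in a fibre, since $D$ has no fixed point on the base. Hence the image is $C'_\iota$. The map factors through $C_\iota$, and a nonconstant map between curves of the same genus $\ge2$ is an isomorphism.

(2) We may change the action on $S'$ by automorphisms of $G$.

First we identify the bases. If some $C_\iota$ is irreducible, then the isomorphism $C_\iota\simeq C'_\iota$ commutes with the hyperelliptic involutions. So it induces an equivariant isomorphism of the bases. This isomorphism is independent of $\iota$, since $A_5$ has trivial centralizer in $PGL(2,\CC)$. If no $C_\iota$ is irreducible, note that the actions on the two bases differ by an automorphism of $A_5$. It lifts to $D$ and extends to $G$ by the identity on $K$, and we apply it. In either case we now have a common base and $D$-equivariant isomorphisms $f_\iota\colon C_\iota\to C'_\iota$ over it, for all $\iota\in\Sigma$.

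Next we make the two embeddings $K\to PGL(2,\bar L)$ conjugate. For $\ZZ_2^2$, $A_4$ and $S_4$ they already are. In the other cases we apply an automorphism of $K$ which raises the rotations to a suitable power and fixes $\Sigma$. It fixes $K\cap D$, so it extends to $G$ by the identity on $D$. This does not affect the maps $f_\iota$.

Let $P$ be the $L$-scheme of $K$-equivariant isomorphisms between the generic fibres which induce the maps $f_\iota$. By \eqref{simply} it is a torsor under a form of $Z^0$. The group $D$ acts semilinearly on $P$ and on this form by conjugation, and $K\cap D$ acts trivially. Hence $P$ descends to a torsor over $L^{A_5}$ under a form of $PGL(2)$, of $\mathbb G_m$, or of the trivial group. The field $L^{A_5}$ is $C_1$, so the torsor has a rational point. This point is an isomorphism of the generic fibres which commutes with both $K$ and $D$.
\end{proof}

\section{An invariant of $G$-threefolds.}\label{Quantum}

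Fix a finite group $G$ and commuting elements $g,h\in G$, and put $\Gamma=\langle g\rangle$. All varieties in this section are smooth and projective. Until the proof of Theorem \ref{invariant} they may be disconnected, and the action need not be faithful. We put $T=\CC^*$ and $H_T^*(\mathrm{pt})=\CC[\lambda]$.

\subsection{Weights of idempotents.}
We use three versions of genus zero Gromov--Witten theory, with different coefficient rings $k$.
\begin{enumerate}
\item[(a)] The ordinary theory of a $G$-variety $Y$. Here $k=\CC$.
\item[(b)] The $T$-equivariant theory of a $(G\times T)$-variety $Y$. Here $k=\CC[\lambda]$.
\item[(c)] The twisted theory of a pair $(Y,\mathcal N)$, where $T$ acts trivially on $Y$ and $\mathcal N$ is a $(G\times T)$-bundle with nonzero $T$-weights. The virtual classes are divided by the equivariant Euler class of $R\pi_*f^*\mathcal N$, and the pairing is modified accordingly. Here $k=\CC(\lambda)$.
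\end{enumerate}
Each version is defined both for $Y$ and for the stack $[Y/\Gamma]$ (see \cite{AGV}, \cite{Tse}). We use only classes of even topological degree. The two state spaces are
\[
A=\Hev(Y)\otimes k,\qquad B=\bigoplus_{\gamma\in\Gamma}B_\gamma,\quad B_\gamma=\Hev(Y^\gamma)^\Gamma\otimes k,
\]
with equivariant cohomology in case (b). Note that $\Gamma$ acts trivially on $Y^g$.

Choose a $G$-invariant ample class $\omega$ divisible by $|\Gamma|$, and count curves of class $\beta$ with the factor $q^{\omega\cdot\beta}$. Choose a homogeneous $k$-basis $\phi_i$ of $A^G$ and put $\theta=\sum\theta_i\phi_i$, where the $\theta_i$ are formal variables. After extension of scalars to $R=k[[q,\theta_i]]$, the big quantum products $\star$ at $\theta$ turn $A$ and $B$ into commutative $R$-algebras. We keep the same letters for them.

The group $G$ acts on the algebra $A$. The algebra $B$ is graded by $\Gamma$. The element $h$ defines an automorphism of $[Y/\Gamma]$, so it acts on the graded algebra $B$. Moreover,
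\begin{equation}\label{untwisted}
B_1=A^\Gamma\quad\text{as algebras.}
\end{equation}
Indeed, a $\Gamma$-cover of a twisted curve of genus zero is trivial if it has no monodromy at the markings. So the moduli stacks with untwisted markings are the quotients by $\Gamma$ of those of $Y$. The correlators and the pairing are all divided by $|\Gamma|$.

\begin{definition}
Let $\Omega$ be an algebraically closed field containing $R$, and let $e$ be a primitive idempotent of $A\otimes_R\Omega$. If $G$ fixes $e$, then $e\in B_1\otimes_R\Omega$, and we put
\[
m(e)=\Tr\bigl(h\mid e\star (B_g\otimes_R\Omega)\bigr).
\]
Otherwise we put $m(e)=0$. The sum of the weights $m(e)$ over all primitive idempotents is denoted by $j(Y)$ in case (a), and by $j(Y,\mathcal N)$ in case (c).
\end{definition}

The weights are sums of roots of unity, so they lie in $\CC$. They do not depend on $\Omega$, and Galois conjugate idempotents have equal weights.

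\begin{lemma}\label{easy}
\begin{enumerate}
\item The numbers $j(Y)$ and $j(Y,\mathcal N)$ do not depend on $\omega$.
\item If $\mathcal N$ is the trivial $G$-line bundle with $T$-weight $\pm1$, then $j(Y,\mathcal N)=j(Y)$.
\item If $G$ acts trivially on $\Hev(Y)$, then $j(Y)=j(Y,\mathcal N)=\Tr(h\mid\Hev(Y^g))$.
\item If no connected component of $Y$ is $G$-invariant, then $j(Y,\mathcal N)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\theta=\theta'+\theta''$, where $\theta'$ is the part of degree two. By the divisor equation the structure constants have the form $\sum_\beta c_\beta(\theta'')\,q^{\omega\cdot\beta}\exp(\theta'\cdot\beta)$. Here $\beta$ runs over the effective classes, regarded as linear forms on $H^2(Y)^G$. So both algebras come by base change from the ring of formal sums $\sum c_\beta(\theta'')Q^\beta$, and over this ring they do not involve $\omega$. The base change homomorphism is injective: only finitely many $\beta$ contribute to each power of $q$, and their exponentials are linearly independent.

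(2) The twist divides all correlators and the pairing by $\pm\lambda$, so it does not change the products.

(3) All the primitive idempotents are fixed, and their sum is $1$.

(4) Each primitive idempotent is supported on one component of $Y$.
\end{proof}

\subsection{Localization.}
Let $W$ be a connected $(G\times T)$-variety. Write $W^T$ as a disjoint union of $G$-invariant closed subvarieties $F$, with normal bundles $\mathcal N_F$. Let $A(W)$ and $B(W)$ be the algebras of case (b). Put
\[
R=\CC[\lambda][[q,\theta_i]],\qquad R'=\CC(\lambda)[[q,\theta_i]],
\]
and let $\mm$ be the maximal ideal of $R'$. The next lemma is a form of Givental's localization argument; compare \cite{Br}, \cite{FL} and \cite[Section 4]{Ir2}.

\begin{lemma}\label{local}
There are elements $\tau_F\in \Hev(F)^G\otimes\mm$ with $\tau_F\equiv\theta|_F \pmod q$, and isomorphisms of $R'$-algebras
\[
A(W)\otimes_R R'\simeq\prod_F A(F,\mathcal N_F)_{\tau_F},\qquad B(W)\otimes_R R'\simeq\prod_F B(F,\mathcal N_F)_{\tau_F},
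\]
where the subscript is the value of the parameter. The first is $G$-equivariant. The second is graded and commutes with $h$. They agree on the subalgebra \eqref{untwisted}.

Consequently, the idempotents which belong to the factor $F$ have total weight $j(F,\mathcal N_F)$.
\end{lemma}

\begin{proof}
We treat $W$ and $[W/\Gamma]$ simultaneously; in the second case $F$ stands for $[F/\Gamma]$. For the moment let the parameter $u$ range over the whole state space. Let $\mathfrak n$ be the ideal generated by $q$ and the coordinates of $u$.

In each theory the fundamental solution is defined by
\[
(M(u)a,b)=(a,b)+\sum_{n,\beta}\frac{q^{\omega\cdot\beta}}{n!}\Bigl\langle a,u,\dots,u,\frac{b}{z-\psi}\Bigr\rangle_{0,n+2,\beta},
\]
where unstable terms are omitted. It satisfies
\begin{equation}\label{qde}
z\,\partial_aM(u)=M(u)\circ(a\,\star_u),\qquad M(u)\equiv 1\pmod{\mathfrak n}.
\end{equation}
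We write $M_W$ for the equivariant theory and $M_F$ for the twisted theory of $(F,\mathcal N_F)$. The coefficients of $M_F$ are polynomials in $z^{-1}$, because $T$ acts trivially on $F$. Those of $M_W$ are rational functions of $\lambda$ and $z$, and we expand them as Laurent series at $z=0$.

Let $\mathbf t(z)$ be a power series in $z$ with values in the state space of $F$ and coefficients in $\mathfrak n$. With dual bases $\phi_\alpha$, $\phi^\alpha$, put
\[
J_F(\mathbf t)=z+\mathbf t(z)+\sum_{n,\beta,\alpha}\frac{q^{\omega\cdot\beta}}{n!}\Bigl\langle \mathbf t(-\psi),\dots,\mathbf t(-\psi),\frac{\phi_\alpha}{z-\psi}\Bigr\rangle^{(F,\mathcal N_F)}_{0,n+1,\beta}\phi^\alpha .
\]
This is a point of Givental's cone. By the structure theorem for the cone (\cite{Gi2}; for twisted orbifold theories see \cite[Appendix B]{CCIT1}) it can be written as $zM_F(\tau)v$. Here $\tau\equiv0\pmod{\mathfrak n}$ does not depend on $z$, and $v\equiv 1\pmod{\mathfrak n}$ is a power series in $z$. The pair $(\tau,v)$ is unique. Indeed, order by order in $\mathfrak n$, the coefficient of $z^0$ determines $\tau$ and the positive powers of $z$ determine $v$.

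Compute $zM_W(u)1|_F$ by the string equation and virtual localization \cite{GP}. Apart from $z+u|_F$, the terms come from fixed stable maps whose last marking goes to $F$. There are two kinds of such maps.

In maps of the first kind, the component carrying the last marking is not mapped into $F$. Then $\psi$ has nonzero $T$-weight, so $1/(z-\psi)$ is regular at $z=0$. Denote the total contribution of these maps by $\mathbf t(z)-u|_F$. It is divisible by $q$.

In maps of the second kind, take the maximal connected subcurve which carries the last marking and is mapped into $F$. It contributes the twisted virtual class. The rest of the curve consists of maps of the first kind, attached at nodes whose smoothings have nonzero weight. Such a node contributes $1/(-\psi-\psi')$, where $\psi$ and $\psi'$ belong to its two branches. At an orbifold node the order of the stabilizer cancels against the gluing multiplicity, as in \cite{CCIT2}. So the other markings and the attached maps together give insertions $\mathbf t(-\psi)$.

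Hence $zM_W(u)1|_F=J_F(\mathbf t)$, and we obtain
\[
M_W(u)1|_F=M_F(\tau_F)v_F,\qquad \tau_F\equiv u|_F,\quad v_F\equiv1\pmod q .
\]
Apply $z\partial_a$ and use \eqref{qde}. This gives
\begin{equation}\label{factor}
M_W(u)a|_F=M_F(\tau_F)\Phi_F(a),\qquad \Phi_F(a)=z\partial_av_F+(\partial_a\tau_F)\star v_F .
\end{equation}
Apply $z\partial_b$ to \eqref{factor}, cancel $M_F(\tau_F)$ and set $z=0$. We get
\begin{equation}\label{mult}
\Phi_F(b\star a)|_{z=0}=(\partial_b\tau_F)\star\Phi_F(a)|_{z=0}.
\end{equation}
The element $v_F|_{z=0}$ is invertible, so $\partial_{b\star a}\tau_F=\partial_b\tau_F\star\partial_a\tau_F$. Thus the map $a\mapsto(\partial_a\tau_F)_F$ is multiplicative. Modulo $q$ it is the restriction to the fixed locus, which is bijective over $\CC(\lambda)$. So it is an isomorphism of algebras. For the same reason $\Phi=(\Phi_F)_F$ is invertible as a power series in $z$.

By uniqueness, $\tau_F$ commutes with the symmetries of the theory. These include $G$ in the case of $W$. In the case of $[W/\Gamma]$ they include $h$, and also the characters of $\Gamma$, which act on the sectors by scalars. On untwisted $\Gamma$-invariant parameters the two constructions coincide, by the proof of \eqref{untwisted} and by uniqueness. Setting $u=\theta$ gives the required isomorphisms.

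Finally, restriction to $F$ is surjective on $G$-invariant classes over $\CC(\lambda)$. Therefore $q$ and the coordinates of $\tau_F$ are part of a regular system of parameters of $R'$. So substituting $\tau_F$ for the parameter of $(F,\mathcal N_F)$ is an injective homomorphism of power series rings. This proves the last assertion.
\end{proof}

\subsection{The Seidel element.}
The next lemma relates the weights of the different factors.

\begin{lemma}\label{sum}
Suppose that all $T$-weights of $\mathcal N_F$ are $\pm1$, and that their sum $c_F$ is constant on each $F$. Then
\[
\sum_F c_F\,j(F,\mathcal N_F)=0 .
\]
\end{lemma}

\begin{proof}
We use the shift operator $\mathbb S$ of the identity cocharacter of $T$. By \cite[Section 3, in particular Theorem 3.14 and Corollary 3.16]{Ir1} it has the following properties.
\begin{enumerate}
\item[(i)] Its coefficients are polynomial in $\lambda$ and $z$. At $z=0$ it is the multiplication by an element $\sigma\in A(W)$. The inverse cocharacter gives $\sigma'\in A(W)$, and $\sigma\star\sigma'$ is a power of $q$.
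\item[(ii)] We have $M_W\circ\mathbb S=\mathcal S\circ M_W$, where $\mathcal S$ acts on the cohomology of a connected component of $W^T$ by
\[
q^{a}\,\Delta\,\exp(-z\partial_\lambda),\qquad \Delta=\frac{\prod(\lambda+\rho^+)}{\prod(-\lambda+\rho^-+z)} .
\]
Here $a$ is an integer depending on the component, and $\rho^\pm$ run over the Chern roots of the part of the normal bundle of weight $\pm1$.
\end{enumerate}
By (ii) and \eqref{factor}, the operator $\Phi\,\mathbb S\,\Phi^{-1}$ acts on the summand of a component of $F$ by
\[
q^{a}\,M_F(\tau_F)^{-1}\,\Delta\,\exp(-z\partial_\lambda)\,M_F(\tau_F).
\]
This operator is regular at $z=0$. By \eqref{mult}, its value there is the multiplication by the image of $\sigma$. We have $M_F(\tau_F)\equiv1\pmod\mm$. So this image equals $q^as$, where $s$ has coefficients in $R'$ and
\begin{equation}\label{leading}
s\equiv\Delta|_{z=0}=\pm\lambda^{c_F}+(\text{a nilpotent class})\pmod \mm .
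\end{equation}

Let $\Omega$ be an algebraic closure of $\Frac R'$. A primitive idempotent $e$ of $A(W)\otimes_R\Omega$ defines a character $\chi_e\colon A(W)\to\Omega$, whose values are integral over $R$. It belongs to one connected component of $W^T$. Let $a(e)$ and $c(e)$ be the corresponding values of $a$ and $c_F$. Let $O$ be an orbit of the absolute Galois group of $\Frac R$ on the set of primitive idempotents, and put
\[
\nu=\prod_{e\in O}\chi_e(\sigma).
\]

The element $\nu$ lies in $\Frac R$ and is integral over the regular ring $R$. Hence $\nu\in R$. The same holds for $\sigma'$, so $\nu$ divides a power of the prime element $q$. Therefore $\nu$ is a power of $q$ times a unit of $R$. The constant term of this unit is invertible in $\CC[\lambda]$, that is, it lies in $\CC^*$.

On the other hand, choose a prime over $\mm$ in the integral closure of $R'$ in $\Omega$. By \eqref{leading}, the element $q^{-a(e)}\chi_e(\sigma)$ is integral over $R'$ and reduces to $\pm\lambda^{c(e)}$ modulo this prime. So $\nu$ is a power of $q$ times a unit of $R'$ with constant term $\pm\prod_{e\in O}\lambda^{c(e)}$.

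Comparing the two descriptions, we get $\sum_{e\in O}c(e)=0$. The weight $m$ is constant on $O$. Multiply by it, sum over all orbits, and apply Lemma \ref{local}.
\end{proof}

\subsection{Blowups.}

\begin{lemma}\label{blowup}
Let $Y$ be a connected $G$-variety, and let $\widetilde Y\to Y$ be the blowup of a smooth invariant subvariety $Z$ of pure codimension $r$. Then
\[
j(\widetilde Y)=j(Y)+(r-1)\,j(Z,\mathcal N)
\]
for a certain $(G\times T)$-bundle $\mathcal N$ on $Z$.
\end{lemma}

\begin{proof}
Let $E\subset \widetilde Y$ be the exceptional divisor. Let $W$ be the blowup of $Y\times\PP^1$ along $Z\times\{0\}$, where $T$ acts on $\PP^1$ with weight $1$ at $0$. The fixed locus of $T$ has three parts:
\begin{itemize}
\item the proper transform $\widetilde Y$ of $Y\times\{0\}$, with normal bundle $\mathcal O(-E)$ of weight $1$;
\item $Y\times\{\infty\}$, with trivial normal bundle of weight $-1$;
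\item a copy of $Z$, whose normal bundle $\mathcal N$ has one weight $1$ and $r$ weights $-1$.
\end{itemize}
Lemmas \ref{sum} and \ref{easy}(1),(2) give
\[
j(\widetilde Y,\mathcal O(-E))=j(Y)+(r-1)\,j(Z,\mathcal N).
\]
This holds for $r=1$ too. Applied to the pair $(\widetilde Y,E)$ in place of $(Y,Z)$, it gives $j(\widetilde Y,\mathcal O(-E))=j(\widetilde Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant}]
Condition \eqref{star} has two consequences for a connected threefold $Y$ with a faithful action.

First, $G$ acts faithfully on every smooth connected invariant curve. Indeed, the kernel acts faithfully on the normal plane at each point of the curve. The character of this representation does not depend on the point, so it is $G$-invariant.

Second, the tangent representation at a $G$-fixed point is irreducible. Otherwise it has a one-dimensional summand, and $[G,G]$ acts faithfully on a complementary summand. Then $G$ is abelian by \eqref{star}, and any subgroup of prime order contradicts \eqref{star}. In particular $Y^G$ is finite.

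We define
\begin{equation}\label{defI}
I(Y)=j(Y)+2\,|Y^G| .
\end{equation}
If $G$ acts trivially on $H^2(Y)$, then by duality it acts trivially on $\Hev(Y)$. So \eqref{formula} follows from Lemma \ref{easy}(3).

By the equivariant weak factorization theorem \cite{AKMW}, an equivariant birational map of smooth projective varieties is a composition of blowups and blowdowns of smooth projective $G$-varieties along smooth invariant centres. So it suffices to consider one blowup. We may assume that $G$ permutes the components of its centre $Z$ transitively. There are three cases.

Suppose that $Z$ is disconnected. Then it contains no $G$-fixed point, and $j(Z,\mathcal N)=0$ by Lemma \ref{easy}(4). Neither term of \eqref{defI} changes.

Suppose that $Z$ is a connected curve. The action on it is faithful. So $Z^g$ is finite, and the noncyclic group $\langle g,h\rangle$ has no fixed point on $Z$. The group $G$ acts trivially on $\Hev(Z)$. By Lemma \ref{easy}(3), $j(Z,\mathcal N)$ is the number of points of $Z^g$ fixed by $h$, which is zero. Again neither term changes.

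Suppose that $Z$ is a point. Then $j(Z,\mathcal N)=1$, so $j$ increases by $2$. The exceptional plane has no $G$-fixed point, so $|Y^G|$ decreases by $1$.
\end{proof}

\section{Conjugacy question.}\label{Conjugate}

Let $G$, $g$, $h$ be as in Theorem \ref{invariant}. Suppose that $G$ acts faithfully on $\PP^3$, and that the action of $\langle g,h\rangle$ lifts to $\CC^4$. Then $h$ preserves each eigenspace of $g$, and \eqref{formula} gives
\begin{equation}\label{P3}
I(\PP^3)=4+2\,|(\PP^3)^G| .
\end{equation}

\begin{theorem}\label{icosa}
The $A_5$-varieties $\PP(V_3\oplus\CC)$ and $\PP(V_4)$ are not equivariantly birational.
\end{theorem}

\begin{proof}
Take $\langle g,h\rangle\simeq\ZZ_2^2$. The first variety has one $A_5$-fixed point and the second has none. By \eqref{P3} the values of $I$ are $6$ and $4$.
\end{proof}

\begin{remark}
No proper subgroup distinguishes these two actions. The restrictions of $V_3\oplus\CC$ and $V_4$ to $A_4$ and to $S_3$ are isomorphic. Their restrictions to the dihedral group of order $10$ have a common two-dimensional irreducible summand $V$. By the no-name lemma both spaces are then birational to $\PP(V)\times\PP^2$.
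\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $G$ and $G'$ are conjugate in some $\Cr_N(\CC)$. By Lemma \ref{base} and Theorem \ref{cbstable} they are not both of conic type. By Theorems \ref{dplist} and \ref{dpstable} they are the classes of $A_5$ on $\PP^2$ and on $X_5$.

These two classes merge for $N\ge4$ by Lemma \ref{rank4}. They do not merge for $N=3$ by Lemma \ref{rank3} and Theorem \ref{icosa}. The latter holds for both choices of $V_3$, so it covers every identification of the two groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
By Blichfeldt's classification \cite{Bl}, each of the groups $A_6$, $A_7$ and $PSp(4,\mathbb F_3)$ gives one conjugacy class of subgroups in $PGL(4,\CC)$. The group $L_2(7)$ gives two classes, exactly one of which lifts to $GL(4,\CC)$. The only other nonabelian simple group is $A_5$, with five classes
\[
\PP(V_3\oplus\CC),\quad \PP(V_4),\quad \PP(U\oplus U),\quad\PP(U\oplus U'),\quad \PP(\operatorname{Sym}^3U).
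\]
For the actions of $A_5$ and $L_2(7)$ which do not lift, a subgroup $\ZZ_2^2$ is covered by a quaternion group whose centre acts by $\pm1$. So it has no fixed point. Lemma \ref{known}(2) separates these actions from those which lift. Theorem \ref{icosa} separates the first two classes of $A_5$.

It remains to show that the last three spaces are birational to $\PP(U)\times\PP^2$. The maps are classical (cf.\ \cite{CS}). For the two reducible representations, project to $\PP(U)$ and apply the no-name lemma.

The secant lines of the twisted cubic give $\PP(\operatorname{Sym}^3U)\sim\PP(\mathcal E)$. Here $\mathcal E$ is an $\bar A_5$-bundle of rank two on $\PP(V_3)$, on which the central involution acts by $-1$. Then $\Hom(U,\mathcal E)$ is an $A_5$-bundle. By the no-name lemma it has an invariant rational section which is generically invertible. Hence $\PP(\mathcal E)\sim\PP(U)\times\PP(V_3)\sim \PP(U)\times\PP^2$.
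\end{proof}

The icosahedral pair has infinitely many solvable analogues. Let $n>1$ be prime to $3$. Let $H_n$ be the $n$-torsion subgroup of the torus $x_1x_2x_3=1$, and put $G_n=H_n\rtimes S_3$. This group acts on $V=\CC^3$ by monomial matrices, and the action on $\PP(V)$ is faithful. It also acts, by translations and permutations, on the closure $X_6\subset(\PP^1)^3$ of the torus. The surface $X_6$ is the del Pezzo surface of degree six. For $n=2$ we get the two actions of $S_4$ studied in \cite{BT} and \cite{HT}.

\begin{theorem}\label{solvable}
The subgroup of $\Cr_2(\CC)$ given by the action of $G_n$ on $X_6$ is not conjugate in $\Cr_3(\CC)$ to any subgroup of $PGL(4,\CC)$. In $\Cr_4(\CC)$ it is conjugate to the subgroup given by $\PP(V)$.
\end{theorem}

\begin{proof}
Choose $l$ with $3l\equiv1\pmod n$. The formulas $x_i=(v_i^3/(v_1v_2v_3))^l$ define an equivariant map $\PP(V)\dashrightarrow X_6$. So the second assertion follows from Lemma \ref{rank4}.

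We check \eqref{star}. The subgroup $H_n$ is its own centralizer, so it meets every nontrivial normal subgroup nontrivially. On this intersection an invariant two-dimensional representation is a sum of two characters. An element of order three in $S_3$ permutes these characters, so it fixes both. The product of the three cyclic permutations of any element of $H_n$ is trivial. Hence both characters have order dividing $3$, and so they are trivial.

Let $g,h$ generate $H_n$, and put $Y=X_6\times\PP^1$. The group $H_n$ has fixed points on $Y$. If $Y\sim\PP^3$, then it has a fixed point on $\PP^3$, so its action there lifts. Then $I(Y)\ge4$ by \eqref{P3}. By \eqref{star} the group $G_n$ has no fixed point on $X_6$, so $I(Y)=j(Y)$. It therefore suffices to show that $|j(Y)|\le2$.

Take for $\omega$ a multiple of $-K_Y$. Since $Y$ is a toric Fano variety, the algebra $A$ at $\theta=0$ is given by Batyrev's presentation \cite{Gi1}. Over the algebraic closure of $\CC((q))$ it is, compatibly with $S_3$, the Jacobian ring of the function
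\[
\sum_{a\ne b}y_a/y_b+w+w^{-1}
\]
on the torus with coordinates $(y_1:y_2:y_3)$ and $w$. At a critical point $w=\pm1$, and $y$ is a permutation of $(1:1:1)$, $(1:1:-1)$ or $(1:\varepsilon:\varepsilon^2)$, where $\varepsilon$ is a primitive cube root of unity. These are $12=\dim\Hev(Y)$ distinct points, and exactly two of them are fixed by $S_3$. By Hensel's lemma, $A\otimes_R\Omega$ is a product of twelve copies of $\Omega$, and $G_n$ fixes exactly two of its primitive idempotents.

Let $e$ be one of these two, and extend the scalars of $B$ to $\Omega$. Suppose that $0\ne x\in e\star B_g$. The pairing is nondegenerate, so $x\star x'\ne0$ for some $x'\in B_{g^{-1}}$. This product lies in $e\star B_1=\Omega e$. Hence $x$ is invertible in $e\star B$, and $e\star B_g=\Omega x$. Thus $|m(e)|\le1$, and $|j(Y)|\le 2$.
\end{proof}

\section{The list of conjugacy classes in $\Cr_N(\CC)$.}\label{List}

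The finite nonsolvable subgroups of $\Cr_2(\CC)$ fall into the following conjugacy classes of $\Cr_N(\CC)$, $N\ge2$. Only the first item depends on $N$.

\begin{itemize}
\item $A_5$.

For $N=2,3$ there are three classes, given by $\PP(V_3)$, $X_5$ and $\PP(U)\times\PP^1$. The values of $I$ on their products with $\PP^1$ are $6$, $4$ and $0$. For $N\ge4$ the first two classes coincide.

\item $S_5$.

There are three classes, given by the quadric, by $X_5$ and by the Clebsch cubic.

\item $L_2(7)$.

There are two classes, given by the plane and by the double plane.

\item $A_6$, $\ZZ_2\times L_2(7)$, $A_5\times A_5$, $A_5\wr S_2$.

Each of these groups has one class.

\item The groups $KD$ of Section \ref{ConBundle} with $K=\ZZ_m$ ($m\ge3$), $A_4$ or $S_4$.

Each isomorphism type has one class, by Theorem \ref{cbstable}.

\item The groups $KD$ with $K=\ZZ_2$, $K=\ZZ_2^2$, or $K$ dihedral of order at least $6$.

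A class of conic type is determined by the curves $C_\iota$ with their $D$-action, as in Theorem \ref{cbstable}. The group $\ZZ_2\times A_5$ has one further class, given by the quadric.
\end{itemize}

\end{document}
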